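\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\Stress}{\mathcal S}
\newcommand{\D}{\mathcal D}

\title{Affine stresses: Hodge--Riemann relations, chambers,\\ and Kalai's reconstruction conjectures}
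\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a simplicial $d$-polytope and let $2\le i\le d/2$. We prove two reconstruction conjectures of Kalai, in the general form given to them by Novik and Zheng, where stresses are regarded as polynomials. First, the $(i-1)$-skeleton and the space of affine $i$-stresses determine the combinatorial type of $P$. For arbitrary $P$, this was known only for $i=2$. Second, if $P$ has no missing faces of dimension $\ge d-i+1$, then the space of affine $i$-stresses determines $P$ up to affine equivalence. The case $d=2i$, which includes Kalai's original conjecture for $4$-polytopes, was open. We then remove the assumption on missing faces. Every simplicial polytope splits canonically into chambers, and the derivatives of its affine $i$-stresses span exactly the sum of the spaces of affine dependencies of the chambers. This gives a necessary and sufficient condition for affine reconstruction.
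\end{abstract}

{\small\noindent{\bf MSC codes:} 05E45, 13F55, 52B05, 52C25}

\section{Introduction}

\subsection{Kalai's reconstruction conjectures}

The affine dependencies among the vertices of a polytope determine it up to affine equivalence. They form the first member of a sequence of spaces $\Stress^a_1(P),\Stress^a_2(P),\dots$ attached to a simplicial polytope $P$. These are the spaces of \emph{affine stresses}, studied by Lee \cite{Lee96} and by Tay, White, and Whiteley \cite{TWW}. An affine $i$-stress is a homogeneous polynomial of degree $i$, in variables indexed by the vertices, and for $i=2$ it amounts to an equilibrium stress on the graph of $P$. The following conjectures ask how much of $P$ can be seen from a single higher stress space. We state them as in \cite[Conjectures 1.1 and 1.2]{NZ}.

\begin{conjecture}\label{conj:comb}
For $2\le i\le d/2$, the combinatorial type of a simplicial $d$-polytope $P$ can be recovered from its $(i-1)$-skeleton together with $\Stress^a_i(P)$.
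\end{conjecture}

\begin{conjecture}\label{conj:aff}
For $2\le i\le d/2$, a simplicial $d$-polytope $P$ whose missing faces all have dimension at most $d-i$ can be recovered from $\Stress^a_i(P)$ up to affine equivalence.
\end{conjecture}

Conjecture \ref{conj:comb} goes back to Kalai's 1994 survey \cite[Conjecture 7]{Kalai}. Novik and Zheng proved it for $i=2$ and for $i$-neighborly polytopes in \cite{NZ21}, and for polytopes whose missing faces have dimension at most $d-2i+1$ in \cite[Theorem 6.8]{NZ}.

The case $i=2$ of Conjecture \ref{conj:aff} (with the graph included in the data) is also due to Kalai, and the general case is due to Novik and Zheng. Cruickshank, Jackson, and Tanigawa \cite{CJT} settled $i=2$ for polytopes with generic vertex coordinates. The main theorem of \cite{NZ} covers polytopes whose missing faces have dimension at most $d-2i+1$. The strongest result so far is that of Murai, Novik, and Zheng \cite{MNZ}, who proved the conjecture for $d>2i$ and left $d=2i$ open. Their proof shows that \emph{every} lower stress space is spanned by derivatives of $i$-stresses. For $d=2i$ this stronger statement can fail \cite[Section 6]{NZ26}. For example, the join of three $3$-cycles has $g$-vector $(1,2,3,1)$, and the first derivatives of its one $3$-stress, a cubic in two linear forms, cannot span a $3$-dimensional space.

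\subsection{Main results}

Let $\D_i(P)\subseteq\Stress^a_1(P)$ be the span of all partial derivatives of order $i-1$ of affine $i$-stresses. This space can be computed from $\Stress^a_i(P)$ alone, and all of our results concern it. For every $2\le i\le d/2$ we prove the following.

\begin{itemize}
\item The $(i-1)$-skeleton and the sign vectors of the elements of $\D_i(P)$ determine the combinatorial type of $P$. Thus Conjecture \ref{conj:comb} holds; see Theorem \ref{thm:comb}.

\item If all missing faces of $P$ have dimension at most $d-i$, then $\D_i(P)=\Stress^a_1(P)$. Thus Conjecture \ref{conj:aff} holds, including the case $d=2i$. The same equality holds for $\Z/2\Z$-homology spheres with generic embeddings; see Theorem \ref{thm:aff}.

\item Let $P$ be any simplicial $d$-polytope. Cut $P$ along all $(d-1)$-simplices whose $(d-i)$-skeleton lies in $\partial P$, and call the pieces \emph{chambers}. Then $\D_i(P)$ is the sum of the spaces of affine dependencies of the vertex sets of the chambers. Consequently, $\Stress^a_i(P)$ determines $P$ up to affine equivalence if and only if every function on the vertices that is affine on each chamber is affine; see Theorem \ref{thm:chambers} and Corollary \ref{cor:iff}.
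\end{itemize}

For the first result we follow the strategy of \cite[Section 4]{NZ21}: a missing face is to be detected by the signs of an affine dependence, obtained by differentiating a stress that comes from a link. There the derivative is taken along a face, and the required signs are conjectural. We differentiate along a different polynomial, chosen so that the Hodge--Riemann relations supply the signs.

For the other two results we study a linear form $\alpha$ that annihilates all $i$-stresses. Multiplication by $\alpha$ lifts to a matrix over the polynomial ring generated by the affine functions. We show that the eigenvalues of this matrix are themselves affine functions, and that its spectral projections cut the fundamental cycle of $\partial P$ into cycles on each of which $\alpha$ is affine.

One limitation should be kept in mind. As in \cite{NZ,MNZ}, the data consist of stresses as polynomials. The paper \cite{NZ21} also proposes versions of Conjecture \ref{conj:comb} in which only the squarefree coefficients, or only their signs, are given. We do not prove these versions for $i\ge3$. For $i=2$ the squarefree coefficients determine the others without reference to the embedding, so Kalai's conjecture on $4$-polytopes is settled under either reading.

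\subsection{Organization of the paper}

Section 2 fixes notation and states the known results that we use. Conjecture \ref{conj:comb} is proved in Section 3. Section 4, which is independent of Section 3, analyzes linear forms that annihilate all $i$-stresses. In Section 5 we deduce Conjecture \ref{conj:aff} and the description of $\D_i(P)$ in terms of chambers.

\section{Preliminaries on face rings and stresses}

\subsection{Linear and affine stresses}

Let $\Delta$ be a simplicial complex on a vertex set $V$. A \emph{missing face} is an inclusion-minimal non-face $M$, and its dimension is $|M|-1$. For $\tau\in\Delta$, let $\st(\tau)=\{\sigma:\sigma\cup\tau\in\Delta\}$ and $\lk(\tau)=\{\sigma\in\st(\tau):\sigma\cap\tau=\emptyset\}$. The subcomplex induced on $W\subseteq V$ is denoted by $\Delta[W]$. Put $R=\R[x_v:v\in V]$ and $x_\sigma=\prod_{v\in\sigma}x_v$. For a complex $\Sigma$ with vertices in $V$, let $I_\Sigma=(x_\sigma:\sigma\subseteq V,\ \sigma\notin\Sigma)$ and $\R[\Sigma]=R/I_\Sigma$.

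Throughout, $\Delta$ comes with a map $p:V\to\R^d$, and $(\Delta,p)$ is of one of two kinds.
\begin{itemize}
\item \emph{The polytopal case:} $\Delta$ is the boundary complex of a simplicial $d$-polytope $P\subset\R^d$ with vertices $p(v)$. A \emph{base point} is any interior point $o$ of $P$.
\item \emph{The generic case:} $\Delta$ is a $\Z/2\Z$-homology $(d-1)$-sphere and $p$ is generic, that is, the coordinates of the points $p(v)$ are algebraically independent over $\Q$. A \emph{base point} is any $o\in\R^d$ such that $p-o$ is generic.
\end{itemize}
In both cases a base point can be chosen outside any given finite union of hyperplanes.

We identify a linear form $y=\sum_v y(v)x_v\in R_1$ with the function $v\mapsto y(v)$. Let $L\subseteq R_1$ be the $(d+1)$-dimensional space of functions that come, via $p$, from affine functions on $\R^d$. Thus an element of $L$ can be evaluated at any point of $\R^d$. The constant function is $c=\sum_v x_v$. For $q\in\R^d$, let $L_q=\{\theta\in L:\theta(q)=0\}$. Given a base point $o$, put
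\[
A(\Sigma)=\R[\Sigma]/(L_o),\qquad B(\Sigma)=\R[\Sigma]/(L),\qquad A=A(\Delta).
\]

For $f\in R$, let $\partial_f$ be the differential operator obtained by substituting $\partial/\partial x_v$ for $x_v$. A polynomial $\omega\in R_k$ is a \emph{linear $k$-stress} on $\Sigma$ if $\partial_f\omega=0$ for all $f\in I_\Sigma+(L_o)$. It is an \emph{affine $k$-stress} if in addition $\partial_c\omega=0$; this notion does not depend on $o$. We write $\Stress^a_k$ for the space of affine $k$-stresses on $\Delta$. It is dual to $B(\Delta)_k$, and $\Stress^a_1$ is the space of affine dependencies of the points $p(v)$. Define
\[
\D_i=\Span\{\partial_f\omega: f\in R_{i-1},\ \omega\in\Stress^a_i\}\subseteq\Stress^a_1 .
\]
For $\alpha\in R_1$, duality gives
\begin{equation}\label{eq:ann}
\partial_\alpha\D_i=0\iff\partial_\alpha\Stress^a_i=0\iff\alpha\cdot B(\Delta)_{i-1}=0 .
\end{equation}
When these conditions hold we say that $\alpha$ \emph{annihilates} $\Stress^a_i$. Every element of $L$ does so, and $\D_i=\Stress^a_1$ if and only if no other linear form does.

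\subsection{The hard Lefschetz theorem and the Hodge--Riemann relations}

\begin{theorem}\label{thm:HL}
Let $o$ be a base point, let $\tau\in\Delta$ (possibly $\tau=\emptyset$), and let $e=d-|\tau|$.
\begin{enumerate}
\item The ring $\R[\st(\tau)]$ is Cohen--Macaulay of dimension $d$, and any basis of $L_o$ is a regular sequence on it. There is an isomorphism $\deg:A_d\to\R$, nonzero on $x_\sigma$ for every facet $\sigma$, such that the pairings $A_k\times A_{d-k}\to\R$ are perfect. Moreover, $A(\st(\tau))=A/(0:x_\tau)$.
\item Multiplication by $c$ is injective on $A(\st(\tau))_k$ whenever $2k<e$.
\item In the polytopal case, $\deg$ can be chosen positive on the monomials of all facets. For $2k\le e$, the map $c^{e-2k}:A(\st(\tau))_k\to A(\st(\tau))_{e-k}$ is then an isomorphism, and
\[
(-1)^k\deg(x_\tau c^{e-2k}\eta^2)>0
\]
for every nonzero $\eta\in A(\st(\tau))_k$ with $c^{e-2k+1}\eta=0$ in $A(\st(\tau))$.
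\end{enumerate}
\end{theorem}

Part 1 is standard \cite{Stanley96}. Part 3, which implies part 2 for polytopes, is the theorem of Stanley \cite{Stanley80} and McMullen \cite{McMullen93} applied to the face of the polar polytope that corresponds to $\tau$; see also \cite{FK}. In the generic case, part 2 is the Lefschetz theorem for spheres \cite{Adi,PP,KX} applied to $\lk(\tau)$; see \cite[Theorem 3.1 and Appendix A]{NZ} for this formulation.

Let $\Vol\in R_d$ be the polynomial with $\partial_f\Vol=\deg(f)$ for all $f\in R_d$. By part 1, $\partial_f\Vol=0$ if and only if $f=0$ in $A$, and the linear stresses on $\st(\tau)$ are exactly the polynomials $\partial_{x_\tau f}\Vol$ with $f\in R$.

We will also need the following consequence.

\begin{lemma}\label{lm:hyperplane}
Let $d=2i$ and let $H\subset\R^d$ be an affine hyperplane. If $\omega\in\Stress^a_i$ involves only variables $x_v$ with $p(v)\in H$, then $\omega=0$.
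\end{lemma}

\begin{proof}
Let $W=\{v:p(v)\in H\}$. If $p(W)$ is affinely independent, then $L$ restricts onto all functions on $W$, so all first derivatives of $\omega$ vanish. This covers the generic case.

Otherwise, $Q=\conv p(W)$ is a polytope of dimension $e\le2i-1$ that is not a simplex, and every face of $\Delta[W]$ spans a proper face of $Q$. Stellarly subdivide the proper faces of $Q$ that are not simplices, in order of decreasing dimension, each time by adding a vertex slightly beyond the face \cite{ES}. This yields a simplicial $e$-polytope $Q'$. No old vertex is moved and no simplex face is destroyed, so $\omega$ is an affine $i$-stress on $\partial Q'$. Since $i>e/2$, Theorem \ref{thm:HL}(3) shows that $B(\partial Q')_i=0$. Hence $\omega=0$.
\end{proof}

\section{Reconstructing the combinatorial type}

In this section we are in the polytopal case. The next proposition shows that $\D_i$ detects all missing faces in the middle range of dimensions.

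\begin{proposition}\label{prop:sign}
Let $2\le i\le d/2$, and let $M$ be a missing face of $\Delta$ with $i+1\le|M|\le d-i+1$. Then there is $\lambda\in\D_i$ such that $\lambda(v)\ge0$ for all $v\notin M$, with strict inequality for at least one $v\notin M$.
\end{proposition}

\begin{proof}
Let $u\in M$. The set $M\setminus u$ spans a face of $P$, and the affine hull of this face contains no other vertex. Hence $p(M)$ is affinely independent. Let $o$ be its barycenter. Since $M$ is not contained in a face, $o$ lies in the interior of $P$, and we take it as the base point. Put
\[
z=\frac1{|M|}\sum_{u\in M}x_u,\qquad\text{so that}\qquad \partial_\theta z=\theta(o)\ \text{ for all }\theta\in L .
\]
Choose $G\subset M$ with $|M\setminus G|=i$. Then $G$ is a face, and $e:=d-|G|\ge2i-1$.

We first construct a stress. Every subset of $M$ of size at most $i-1$ lies in $\st(G)$, so $z^{i-1}$ is a linear $(i-1)$-stress on $\st(G)$. It therefore equals $\partial_{x_Gf}\Vol$ for some $f\in R_{e-i+1}$. By Theorem \ref{thm:HL}(3), there is $\eta\in R_{i-1}$ with $f=c^{e-2i+2}\eta$ in $A(\st(G))$. Define
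\[
\rho=\partial_{x_Gc^{e-2i+1}\eta}\Vol,\qquad \omega=\rho-\frac{z^i}{i}.
\]
Then $\rho$ is a linear $i$-stress on $\st(G)$ and $\partial_c\rho=z^{i-1}$. Since $|M|>i$, the polynomial $z^i$ is a linear $i$-stress on $\Delta$, and $\partial_c(z^i/i)=z^{i-1}$. Thus $\omega\in\Stress^a_i$.

Let $\lambda=(-1)^{i-1}\partial_\eta\omega\in\D_i$, and let $v\notin M$. As $z$ does not involve $x_v$,
\[
\lambda(v)=(-1)^{i-1}\partial_{x_v\eta}\rho=(-1)^{i-1}\deg(x_Gx_vc^{e-2i+1}\eta^2).
\]
If $G\cup v\notin\Delta$, then $x_Gx_v=0$ in $A$, so $\lambda(v)=0$ and $\partial_{x_v}\rho=0$. Suppose that $G\cup v\in\Delta$. The equation $\partial_{x_v}z^{i-1}=0$ says that $c^{e-2i+2}\eta=0$ in $A(\st(G\cup v))$. This is the hypothesis of the Hodge--Riemann inequality for $\tau=G\cup v$ and $k=i-1$, because $d-|\tau|=e-1\ge2k$. Hence $\lambda(v)\ge0$. Equality forces $\eta=0$ in $A(\st(G\cup v))$, and then again $\partial_{x_v}\rho=0$.

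It remains to rule out that $\lambda(v)=0$ for all $v\notin M$. In that case $\rho$ involves only the variables $x_u$ with $u\in M$. Since $p(M)$ is affinely independent, $L_o$ restricts onto the space of all functions on $M$ with sum zero. As $L_o$ annihilates $\rho$, it follows that $\rho$ is a multiple of $z^i$. The multiple is nonzero because $\partial_c\rho=z^{i-1}$. So the monomial $x_{M\setminus G}$ occurs in $\rho$. This is impossible, since $M\setminus G\notin\st(G)$.
\end{proof}

\begin{theorem}\label{thm:comb}
Let $2\le i\le d/2$ and let $P$ be a simplicial $d$-polytope. The $(i-1)$-skeleton of $\partial P$ and the set of sign vectors of the elements of $\D_i(P)$ determine $\partial P$. In particular, Conjecture \ref{conj:comb} holds.
\end{theorem}

\begin{proof}
We recover the faces of size $k=i+1,\dots,d$ in turn. It suffices to decide, for a $k$-set $M$ all of whose proper subsets are faces, whether $M$ is a face.

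Let $k\le d-i+1$. If $M$ is a face, then some $\theta\in L$ is zero on $M$ and positive on $V\setminus M$. Since $\sum_v\theta(v)\lambda(v)=0$ for all $\lambda\in\D_i$, no $\lambda$ as in Proposition \ref{prop:sign} exists. If $M$ is not a face, then such a $\lambda$ does exist. Thus the sign vectors decide the question.

For $k\ge d-i+2$ we use the argument of Perles and Dancis \cite{Dancis}. The set $M$ is a non-face if and only if $\tilde H_{k-2}(\Delta[M];\R)\ne0$. By Alexander duality, this is equivalent to $\tilde H_{d-k}(\Delta[V\setminus M];\R)\neq0$. The latter group depends only on the $(d-k+1)$-skeleton, and $d-k+1\le i-1$.
\end{proof}

\section{Linear forms that annihilate all $i$-stresses}

In this section $(\Delta,p)$ is polytopal or generic, $2\le i\le d/2$, and $\alpha\in R_1$ annihilates $\Stress^a_i$. We make no assumption on missing faces. Our goal is the following decomposition of the degree map, which we regard as a linear functional on $R_d$.

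\begin{theorem}\label{thm:split}
There are a base point $o$, elements $a_1,\dots,a_m\in L$, and linear functionals $\Lambda_1,\dots,\Lambda_m$ on $R_d$ with $\Lambda_1+\dots+\Lambda_m=\deg$, such that $\Lambda_j$ vanishes on all multiples of
\begin{enumerate}
\item the elements of $L_o$;
\item the monomials $x_\tau$ with $\tau\notin\Delta$ and $|\tau|\le d-i+1$;
\item the variables $x_v$ with $v\notin U_j$, where $U_j:=\{v\in V:\alpha(v)=a_j(v)\}$.
\end{enumerate}
\end{theorem}

\subsection{Lifting to free modules}

Let $T\subseteq R$ be the subalgebra generated by $L$. It is a polynomial ring in $d+1$ variables, and we denote its field of fractions by $\KK$. Let $\Sigma$ be $\Delta$ or the star of a vertex. Then $\R[\Sigma]$ is a finitely generated Cohen--Macaulay $T$-module of dimension $d$. By the Auslander--Buchsbaum formula, its minimal graded free resolution has the form
\[
0\to K(\Sigma)\to F(\Sigma)\to\R[\Sigma]\to0 .
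\]
For any base point $o$, a basis of $L_o$ is regular on both $T$ and $\R[\Sigma]$, and $T/(L_o)=\R[c]$. Hence
\begin{equation}\label{eq:tor}
\big(K(\Sigma)/LK(\Sigma)\big)_{k+1}=\Tor_1^T(\R[\Sigma],\R)_{k+1}\cong\ker\big(c:A(\Sigma)_k\to A(\Sigma)_{k+1}\big),
\end{equation}
and this isomorphism is natural with respect to homogeneous $T$-linear maps between the rings $\R[\Sigma]$. By Theorem \ref{thm:HL}(2), the right-hand side is zero for $k\le i-1$. Therefore
\begin{equation}\label{eq:low}
K(\Sigma)_k=0\quad\text{and}\quad F(\Sigma)_k=\R[\Sigma]_k\qquad\text{for all }k\le i.
\end{equation}

Let $F'(\Sigma)\subseteq F(\Sigma)$ be the submodule generated by the elements of degree at most $i-1$. It is a free direct summand. Every homogeneous $T$-linear map $\R[\Sigma]\to\R[\Sigma']$ lifts to a homogeneous map $F(\Sigma)\to F(\Sigma')$. By \eqref{eq:low}, \emph{if the map has degree $0$ or $1$, then the restriction of the lift to $F'(\Sigma)$ is unique.}

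Write $F,F',K$ for $F(\Delta),F'(\Delta),K(\Delta)$. For each vertex $v$, fix a lift $\hat x_v:F\to F$ of multiplication by $x_v$, and a lift $r_v:F\to F(\st(v))$ of the surjection $\R[\Delta]\to\R[\st(v)]$. For $y\in R_1$, put $\hat y=\sum_v y(v)\hat x_v$. By uniqueness, if $\theta\in L$, then $\hat\theta$ acts on $F'$ as multiplication by the scalar $\theta\in T$. Finally, let $N\subseteq K$ be the submodule generated by $K_{i+1}$. Since $K$ is free and vanishes in lower degrees, $N=T\otimes_\R K_{i+1}$.

\begin{lemma}\label{lm:lifts}
The following statements hold.
\begin{enumerate}
\item $\hat\alpha F'\subseteq F'$. Likewise, for every vertex $v$, the lift $\hat\alpha_v$ of multiplication by $\alpha$ on $\R[\st(v)]$ preserves $F'(\st(v))$, and $r_v\hat\alpha=\hat\alpha_vr_v$ on $F'$.
\item If $\xi\in\KK\otimes_T F'$ and $r_v\xi=0$, then $\hat x_v\xi=0$, and $r_v\hat y\xi=0$ for all $y\in R_1$.
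\item $\hat\alpha N\subseteq N$, and $(\hat y\hat\alpha-\hat\alpha\hat y)F'\subseteq N$ for all $y\in R_1$.
\item For every nonzero $h\in L$, the map $K_{i+1}\to\bigoplus_{v:\,h(v)\ne0}K(\st(v))_{i+1}$ with components $r_v$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:ann}, $\alpha\R[\Delta]_{i-1}\subseteq L\R[\Delta]_{i-1}$, and the same inclusion holds in the quotient $\R[\st(v)]$. With \eqref{eq:low}, this shows that $F'$ and $F'(\st(v))$ are preserved. The identity in part 1 follows from the uniqueness of lifts.

Both multiplication by $x_v$ on $\R[\Delta]$ and the composition $\R[\Delta]\xrightarrow{y}\R[\Delta]\to\R[\st(v)]$ factor through the surjection $\R[\Delta]\to\R[\st(v)]$. By uniqueness, the restrictions of $\hat x_v$ and $r_v\hat y$ to $F'$ factor through $r_v$. This gives part 2.

By \eqref{eq:tor}, $K_{i+1}$ is identified with the space of $w\in A_i$ such that $cw=0$. If $d>2i$, this space is zero. If $d=2i$, the map $w\mapsto\partial_w\Vol$ identifies it with $\Stress^a_i$. In both cases it is annihilated by $\alpha$. So, by naturality, $\hat\alpha K_{i+1}\subseteq(LK)_{i+2}=LK_{i+1}$, whence $\hat\alpha N\subseteq N$. The commutator in part 3 lifts the zero map and has degree $2$. It therefore sends the generators of $F'$ to elements of $K$ of degree at most $i+1$, and these lie in $N$.

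In part 4 we may assume that $d=2i$. By naturality, an element of the kernel corresponds to some $w$ that vanishes in $A(\st(v))$, that is, satisfies $x_vw=0$, whenever $h(v)\ne0$. The stress $\partial_w\Vol$ then involves only vertices at which $h$ vanishes. It is zero by Lemma \ref{lm:hyperplane} (or trivially, if $h$ is constant).
\end{proof}

\subsection{The eigenvalues are affine functions}

\begin{proposition}\label{prop:diag}
The operator $\hat\alpha$ on $\KK\otimes_TF'$ is diagonalizable, and its eigenvalues belong to $L$. If $\xi$ is an eigenvector with eigenvalue $a$, then $r_v\xi=0$ for every $v$ with $\alpha(v)\ne a(v)$.
\end{proposition}

\begin{proof}
Extend each $\theta\in L$ to the linear function on $\R^{d+1}$ whose value at $(q,1)$ is $\theta(q)$. Then $T[t]$ is the ring of polynomial functions on $\R^{d+1}\times\R$. For $v\in V$, let $\hat p(v)=(p(v),1,\alpha(v))\in\R^{d+1}\times\R$.

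Let $\chi_v\in T[t]$ be the characteristic polynomial of $\hat\alpha_v$ on $F'(\st(v))$. We claim that $\chi_v$ is invariant under translations along $\hat p(v)$. Let $T_v$ be the subalgebra generated by $L_{p(v)}$, so that $T=T_v[c]$. Neither the elements of $L_{p(v)}$ nor $\beta=\alpha-\alpha(v)c$ involve $x_v$, so they act on the subring $\R[\lk(v)]$ of $\R[\st(v)]$. Furthermore,
\[
\R[\st(v)]=\R[\lk(v)][x_v]=\R[\lk(v)][c]=T\otimes_{T_v}\R[\lk(v)].
\]
Thus $F(\st(v))$ is obtained by extension of scalars from a minimal free cover of $\R[\lk(v)]$ over $T_v$. In a basis of that cover, multiplication by $\beta$ has a lift with entries in $T_v$. On $F'(\st(v))$ this lift equals $\hat\alpha_v-\alpha(v)c$, by uniqueness. Hence $\chi_v\in T_v[t-\alpha(v)c]$. This ring consists of exactly the polynomials invariant along $\hat p(v)$, and the claim follows.

The characteristic polynomial of $\hat\alpha$ on $F'$ is homogeneous in $T[t]$ and monic in $t$. Let $f$ be one of its irreducible factors, taken monic in $t$. Then $f$ is homogeneous, and it is irreducible in $\KK[t]$ by Gauss's lemma. Let $\xi\in\KK\otimes_TF'$ be any nonzero vector annihilated by a power of $f(\hat\alpha)$, and put $U=\{v:r_v\xi\ne0\}$. By Lemma \ref{lm:lifts}(2),
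\begin{equation}\label{eq:vanish}
\hat y\xi=0\quad\text{for every }y\in R_1\text{ that vanishes on }U.
\end{equation}
A nonzero $\theta\in L$ has $\hat\theta\xi=\theta\xi\ne0$, so it cannot vanish on $U$. In other words, $p(U)$ affinely spans $\R^d$.

For $v\in U$, the nonzero vector $r_v\xi$ is annihilated by a power of $f(\hat\alpha_v)$. So $f$ divides $\chi_v$ in $\KK[t]$, and hence in $T[t]$. A factor of a nonzero polynomial that is independent of one variable is itself independent of that variable. Thus $f$ is invariant under translations by the subspace $\Span\{\hat p(v):v\in U\}$. This subspace projects onto $\R^{d+1}$. It does not contain the $t$-axis, since $f$ depends on $t$. It is therefore the hyperplane $t=a$ for some $a\in L$, and $f$ is a polynomial in $t-a$. Being homogeneous and irreducible, $f$ equals $t-a$.

Since $\hat p(v)$ lies in this hyperplane, $\alpha(v)=a(v)$ for all $v\in U$. Now \eqref{eq:vanish} with $y=\alpha-a$ gives $\hat\alpha\xi=a\xi$. So every generalized eigenvector is an eigenvector, and all assertions follow.
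\end{proof}

Let $a_1,\dots,a_m\in L$ be the distinct eigenvalues, and let $U_j=\{v:\alpha(v)=a_j(v)\}$. The projection of $\KK\otimes_TF'$ onto the $j$th eigenspace is
\[
\pi_j=\prod_{k\ne j}\frac{\hat\alpha-a_k}{a_j-a_k}.
\]
By Proposition \ref{prop:diag} and Lemma \ref{lm:lifts}(2),
\begin{equation}\label{eq:support}
\hat x_v\pi_j=0\quad\text{and}\quad r_v\hat y\pi_j=0\qquad\text{for all }v\notin U_j\text{ and }y\in R_1 .
\end{equation}

\subsection{The spectral projections commute with multiplication}

The next proposition is the step that handles the middle degree $d=2i$. In it, elements of $R_{i-1}$ are viewed in $\R[\Delta]_{i-1}=F'_{i-1}$.

\begin{proposition}\label{prop:commute}
For all $x,y\in R_1$, $b\in R_{i-2}$, and $1\le j\le m$, we have $\hat x\pi_j(yb)=\hat y\pi_j(xb)$.
\end{proposition}

\begin{proof}
Let $w_j=\hat x\pi_j(yb)-\hat y\pi_j(xb)$. For $g\in T[t]$, put
\[
u_g=\hat x\,g(\hat\alpha)(yb)-\hat y\,g(\hat\alpha)(xb)=\sum_kg(a_k)w_k .
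\]
We have $u_1=0$ by \eqref{eq:low}. By Lemma \ref{lm:lifts}(1) and (3), $u_{tg}-\hat\alpha u_g\in N$ and $\hat\alpha N\subseteq N$. Induction on the degree in $t$ shows that $u_g\in N=T\otimes_\R K_{i+1}$ for all $g$.

Taking $g=\prod_{k\ne j}(t-a_k)$, we find that $w_j=u_g/g(a_j)$ lies in $\KK\otimes_\R K_{i+1}$. Here $u_g$ has degree $i+m-1$ and $g(a_j)$ has degree $m-1$. So the coordinates of $w_j$ in a basis of $K_{i+1}$ are homogeneous rational functions of degree $-1$, and their denominators are products of elements of $L$. If $w_j\neq0$, then one of these coordinates has a pole along some nonzero $h\in L$. We show that this cannot happen.

Let $v$ be a vertex with $h(v)\ne0$. We claim that $r_vw_j\in\KK\otimes_\R K(\st(v))_{i+1}$ has no pole along $h$. If $v\notin U_j$, then $r_vw_j=0$ by \eqref{eq:support}. If $v\in U_j$, take
\[
g=\prod_{k\ne j,\ v\in U_k}(t-a_k).
\]
For each $k\ne j$, either $g(a_k)=0$ or $r_vw_k=0$. Hence
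\[
g(a_j)\,r_vw_j=r_vu_g\in T\otimes_\R K(\st(v))_{i+1}.
\]
Every factor $a_j-a_k$ of $g(a_j)$ vanishes at $v$, so none is proportional to $h$. This proves the claim.

By Lemma \ref{lm:lifts}(4), the coordinates of $w_j$ are $\R$-linear combinations of the coordinates of the vectors $r_vw_j$ with $h(v)\ne0$. Thus they have no pole along $h$, and so $w_j=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
The elements $a_j$ were defined without reference to a base point. Choose a base point $o$ at which their values are distinct. Let $T^\circ\subset\KK$ be obtained from $T$ by inverting $c$ and all $a_j-a_k$ with $j\ne k$. The map $T\to T/(L_o)=\R[c]$, $\theta\mapsto\theta(o)c$, extends to a map $T^\circ\to\R[c,c^{-1}]$. Each $\pi_j$ is a degree $0$ endomorphism of $T^\circ\otimes_TF'$, so it can be reduced along this map.

The modules $\bar F=F/L_oF$ and $\bar F'=F'/L_oF'$ are free over $\R[c]$, and $\bar F_k=A_k$ for $k\le i$ by \eqref{eq:low}. Since $\bar F'$ is generated in degrees at most $i-1$, the degree $i-1$ part of $\bar F'[c^{-1}]$ is $A_{i-1}$. Hence $\pi_j$ induces an endomorphism $\bar\pi_j$ of $A_{i-1}$, and $\sum_j\bar\pi_j$ is the identity. Also, $\hat y$ induces multiplication by $y$ from $A_{i-1}$ to $A_i\subseteq\bar F[c^{-1}]$. Thus Proposition \ref{prop:commute} and \eqref{eq:support} give the following identities in $A_i$:
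\begin{equation}\label{eq:reduced}
x\,\bar\pi_j(yb)=y\,\bar\pi_j(xb),\qquad\text{and}\qquad x_v\,\bar\pi_j(A_{i-1})=0\ \text{ for }v\notin U_j .
\end{equation}

Write a monomial of degree $d$ as a product $fg$ of monomials of degrees $i-1$ and $d-i+1$, and set
\[
\Lambda_j(fg)=\deg\big(\bar\pi_j(f)\,g\big).
\]
Any two such factorizations are connected by steps that exchange one variable of $f$ with one variable of $g$. By the first identity in \eqref{eq:reduced}, these steps do not change the right-hand side. So $\Lambda_j$ is a well-defined functional on $R_d$, and by linearity the formula holds for all $f\in R_{i-1}$ and $g\in R_{d-i+1}$. Clearly $\sum_j\Lambda_j=\deg$. Each polynomial listed in the theorem has degree at most $d-i+1$, so it can be placed in the factor $g$. Those in items 1 and 2 are zero in $A$, and item 3 follows from the second identity in \eqref{eq:reduced}.
\end{proof}

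\section{Reconstructing the affine type}

\subsection{Polytopes and spheres without large missing faces}

For $d>2i$, the following theorem is contained in \cite{MNZ}. For $d=4$ and generic embeddings, see \cite{CJT}.

\begin{theorem}\label{thm:aff}
Let $2\le i\le d/2$. Let $(\Delta,p)$ be the boundary complex of a simplicial $d$-polytope with its vertex positions, or a $\Z/2\Z$-homology $(d-1)$-sphere with a generic embedding. If all missing faces of $\Delta$ have dimension at most $d-i$, then $\D_i=\Stress^a_1$. In particular, $\Stress^a_i$ determines $p$ up to an invertible affine transformation, and Conjecture \ref{conj:aff} holds.
\end{theorem}

\begin{proof}
Let $\alpha$ annihilate $\Stress^a_i$, and apply Theorem \ref{thm:split}. By assumption, $I_\Delta$ is generated in degrees at most $d-i+1$. So each $\Lambda_j$ factors through $A_d$ and is a multiple of $\deg$. At least one $\Lambda_j$ is nonzero, and this functional is nonzero on $x_\sigma$ for every facet $\sigma$. Hence $U_j=V$, that is, $\alpha=a_j\in L$. Thus $\D_i=\Stress^a_1$, and $\Stress^a_1$ determines $p$ up to an invertible affine transformation.
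\end{proof}

A polytope determines all of its stress spaces. So under the same assumption $\Stress^a_i(P)$ determines $\Stress^a_j(P)$ for every $j$, which proves \cite[Conjecture 1.3]{NZ} as well.

\subsection{Arbitrary simplicial polytopes}

From now on we are in the polytopal case, and $2\le i\le d/2$ is fixed.

\begin{definition}
A \emph{wall} of $P$ is a $d$-element set $\sigma\subseteq V$ all of whose subsets of size $d-i+1$ are faces of $\Delta$. A \emph{chamber} is a connected component of
\[
P\setminus\bigcup_{\sigma\text{ a wall}}\conv p(\sigma).
\]
For a chamber $C$, let $V(C)$ be the set of vertices $v$ such that $p(v)$ lies in the closure of $C$.
\end{definition}

Every facet is a wall. If all missing faces have dimension at most $d-i$, there are no other walls, and the interior of $P$ is the only chamber. For $i=2$, the walls are the facets and the missing faces of dimension $d-1$.

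\begin{theorem}\label{thm:chambers}
Let $P$ be any simplicial $d$-polytope. A function $\alpha:V\to\R$ annihilates $\Stress^a_i(P)$ if and only if, for every chamber $C$, it agrees on $V(C)$ with an affine function. Equivalently,
\[
\D_i(P)=\sum_{C}\{\lambda\in\Stress^a_1(P):\lambda(v)=0\text{ for all }v\notin V(C)\}.
\]
\end{theorem}

The proof uses the correspondence between top-degree linear stresses and cycles. Fix a base point $o$. For an ordered $d$-set $\sigma=(v_1,\dots,v_d)$, let $[\sigma]=\det(p(v_1)-o,\dots,p(v_d)-o)$. If $\Lambda$ is a functional on $R_d$ that vanishes on $L_oR_{d-1}$, define the simplicial $(d-1)$-chain
\[
Z(\Lambda)=\sum_\sigma\Lambda(x_\sigma)\,[\sigma]\,\sigma ,
\]
where each $d$-subset of $V$ appears once, in any order. This chain is a cycle. Indeed, the coefficient of a $(d-1)$-set $\tau$ in its boundary is $\pm\Lambda(x_\tau\theta)$, where $\theta(v)=[\tau,v]$, and $\theta\in L_o$. In particular, $Z(\deg)$ is a nonzero multiple of the fundamental cycle of $\Delta$. We also use the following standard fact \cite{Lee96,TWW}.

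\begin{lemma}\label{lm:cycles}
Let $\Gamma$ be a pure $(d-1)$-dimensional complex with $[\sigma]\ne0$ for all of its facets. Then $Z$ is an isomorphism from the dual of $A(\Gamma)_d$ onto the space of real $(d-1)$-cycles of $\Gamma$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:chambers}]
The two formulations are equivalent by taking orthogonal complements, so we prove the first.

Suppose that $\alpha$ annihilates $\Stress^a_i(P)$, and apply Theorem \ref{thm:split}. The cycle $Z(\Lambda_j)$ is supported on walls contained in $U_j$. Map it to $\R^d$ by $p$, and let $n_j(q)\in\R$ be its winding number around a point $q$ that lies on none of these walls. The function $n_j$ is constant on each chamber, and it is zero outside $\conv p(U_j)$. Since $\sum_jZ(\Lambda_j)=Z(\deg)$, the sum $\sum_jn_j$ is nonzero on every chamber. So for each chamber $C$ there is $j$ with $C\subseteq\conv p(U_j)$. Each $p(v)$ with $v\in V(C)$ is then a vertex of $P$ that lies in $\conv p(U_j)$. Hence $V(C)\subseteq U_j$, and $\alpha$ agrees with $a_j$ on $V(C)$.

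For the converse, let $\Gamma$ be the complex generated by the walls. It contains $\Delta$ and has the same faces of size at most $d-i+1$. We first check that $p$ realizes $\Gamma$ as a geometric simplicial complex; compare \cite{MN}. If it does not, then there is a minimal affine dependence whose positive and negative supports are both faces of $\Gamma$. These supports are disjoint and have at most $d+2$ elements in total. So one of them has size at most $d/2+1\le d-i+1$ and is a face of $\Delta$. But a proper face of $P$ does not meet the convex hull of the remaining vertices, a contradiction.

The chambers are thus the bounded components of the complement of a geometric $(d-1)$-complex in $\R^d$. For a chamber $C$, let $Z_C$ be the sum of the walls that have $C$ on exactly one side, oriented as the boundary of $C$. Then $Z_C$ is a cycle with vertices in $V(C)$, and $\sum_CZ_C$ is the fundamental cycle of $\Delta$. Choose a base point $o$ outside the affine hulls of all walls. Lemma \ref{lm:cycles}, applied to the support of $Z_C$, gives a functional $\Lambda_C$ on $A(\Gamma)_d$ that satisfies $Z(\Lambda_C)=Z_C$ and vanishes on multiples of $x_v$ for $v\notin V(C)$. The same lemma, applied to $\Gamma$, shows that $\sum_C\Lambda_C$ is a nonzero multiple of $\deg$.

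Now suppose that $\alpha$ agrees with $a_C\in L$ on $V(C)$ for every $C$, and let $\omega\in\Stress^a_i(P)$. Write $\omega=\partial_f\Vol$ with $f\in R_{d-i}$. Since $\partial_c\omega=0$, we have $cf\in I_\Delta+(L_o)$. The ideals $I_\Delta$ and $I_\Gamma$ agree in degree $d-i+1$, so $cf=0$ in $A(\Gamma)$. For every $g\in R_{i-1}$ we obtain
\[
\Lambda_C(\alpha fg)=\Lambda_C(a_Cfg)=a_C(o)\,\Lambda_C(cfg)=0 .
\]
Summing over $C$ gives $\deg(\alpha fg)=0$ for all $g$, that is, $\partial_\alpha\omega=0$.
\end{proof}

\begin{corollary}\label{cor:iff}
For a simplicial $d$-polytope $P$ and $2\le i\le d/2$, the following are equivalent.
\begin{enumerate}
\item Every simplicial $d$-polytope $P'$ with vertices labeled by $V$ and with $\Stress^a_i(P')=\Stress^a_i(P)$ is the image of $P$ under a label-preserving affine map.
\item Every function on $V$ that is affine on $V(C)$ for each chamber $C$ is affine on $V$.
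\end{enumerate}
If these conditions fail, then a polytope $P'$ violating the first one can be chosen with the same boundary complex as $P$.
\end{corollary}

\begin{proof}
If condition 2 holds, then $\Stress^a_1(P)=\D_i(P)=\D_i(P')\subseteq\Stress^a_1(P')$ by Theorem \ref{thm:chambers}. Both ends have dimension $|V|-d-1$, so they are equal, and condition 1 follows.

Otherwise, some $\alpha\notin L$ annihilates $\Stress^a_i(P)$. Add $\varepsilon\alpha(v)$ to the first coordinate of each $p(v)$. For small $\varepsilon\neq0$, this gives a simplicial polytope $P'$ with the same boundary complex. Every affine $i$-stress on $P$ is an affine $i$-stress on $P'$. Both stress spaces have dimension $g_i(\Delta)$, so they coincide. As $\alpha\notin L$, the new first coordinate is not an affine function of the old coordinates, and condition 1 fails.
\end{proof}

\begin{remark}
Suppose that $g_i(P)=0$, that is, $\Stress^a_i(P)=0$. Theorem \ref{thm:chambers} then says that every set $V(C)$ is affinely independent. So each $Z_C$ is the boundary of a $d$-simplex, and the closures of the chambers triangulate $P$ with no interior faces of dimension at most $d-i$. This is the generalized lower bound theorem of Murai and Nevo \cite{MN} for polytopes. Theorem \ref{thm:chambers} can therefore be read as a common extension of that theorem and of Conjecture \ref{conj:aff}, which describe its two extreme cases.
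\end{remark}

\end{document}
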